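\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\val}[1]{\lvert #1\rvert}
\newcommand{\num}[1]{\underline{#1}}
\newcommand{\red}{\to^{*}}
\newcommand{\true}{\mathsf{tt}}
\newcommand{\false}{\mathsf{ff}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\now}{\mathrm{now}}
\newcommand{\step}{\mathrm{step}}

\begin{document}

\title[What Monads Cannot Help Forgetting]{What Monads Cannot Help Forgetting:\\ Weak Bisimilarity and the Incompleteness of Domain Models}
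\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The delay monad models recursion by counting steps, and equations such as $\beta$ hold only once the steps are forgotten. Weak bisimilarity forgets them, but also identifies all divergent programs. We ask whether some other model can validate the equations of the untyped $\lambda$-calculus and nothing more. For reflexive domains this is a long-standing question of Honsell and Ronchi Della Rocca.

We show that the answer is no, for every monad, whenever the domain of values is finitely approximable. This covers all Scott domains, continuous lattices and FS-domains, all countably based reflexive domains, and the stable, strongly stable and relational semantics. We construct one $\lambda$-definable iteration operator that respects weak bisimilarity in all these models at once. It follows that they share an equation outside $\lambda\beta\eta$, and that each non-trivial one has a $\Pi^0_2$-hard theory. For these models, this proves the conjecture of Berline, Manzonetto and Salibra that the theory is never recursively enumerable.
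\end{abstract}

\maketitle

\section{Introduction}

A semantics of general recursion has to account for programs that do not terminate. Capretta's delay monad~\cite{Cap05}, the coinductive solution of $DX\cong X+DX$, does so by recording each computation step. Its guarded variant $D^\kappa$ also models higher-order languages. For instance, the values of the untyped $\lambda$-calculus can be interpreted in a guarded recursive type $U\cong\triangleright(U\to D^\kappa U)$, and effects can be added by changing the monad~\cite{MV21}.

M{\o}gelberg and Zwart~\cite{MZ25} studied which effects can be added by a distributive law, and found that steps get in the way of equations. Idempotence, for example, often rules out such a law. It is recovered by working up to weak bisimilarity, which ignores finitely many steps. The same happens to the $\beta$-rule, which costs one step.

Weak bisimilarity restores these equations but also adds new ones, because it identifies all computations that step forever. One would like a model that forgets the steps and nothing else, so that two programs have the same denotation exactly when they are provably equal. Domain theory is the natural place to look. There $\beta$ holds exactly, and divergent terms need not be identified: the term $\Omega$ can be given the denotation of any closed term~\cite{BB79}.

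Honsell and Ronchi Della Rocca~\cite{HR92} asked whether the theory of some reflexive domain is exactly $\lambda\beta$ or $\lambda\beta\eta$. This is Problem~22 in the TLCA list of open problems; see also~\cite{HP09,BM22}. Berline, Manzonetto and Salibra~\cite{BMS09} conjectured a stronger negative answer: no model in Scott's continuous semantics or its refinements has a recursively enumerable theory. The partial results known to us concern graph models, effective models and extensional Scott domains. We review them in Section~\ref{sec:related}.

\subsection*{Forgetting Steps in Domain Models}

We show that weak bisimilarity cannot be avoided, whichever monad is used. Our only assumption is that the identity on the domain of values is a limit of maps that each retain a finite amount of information. We call such models \emph{finitely approximable}. They need not be effective, extensional or sensible.

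We first construct an iteration operator as a $\lambda$-term, and prove that it behaves in the same way in all finitely approximable models (Theorem~\ref{thm:go}). All its divergent runs have one denotation, which lies below the denotation of every closed term. Above that element, the operator computes least solutions of computable systems of recursion equations. In particular it interprets interaction trees up to weak bisimilarity, modulo any equations that the effects satisfy (Theorem~\ref{thm:trees}).

Two no-go theorems follow. Every consistent recursively enumerable theory misses an equation that holds in all finitely approximable models (Theorem~\ref{thm:incomplete}). And every non-trivial finitely approximable model has a $\Pi^0_2$-hard theory (Theorem~\ref{thm:hard}). The second bound is optimal. For the identity monad, these theorems answer the question of Honsell and Ronchi Della Rocca, and prove the conjecture of Berline, Manzonetto and Salibra, for all the classes of domains listed in the abstract.

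The proof imitates the guarded model inside a domain. We charge one step for each $\beta$-reduction, and let a step discard all but a finite amount of information. Under this semantics a program cannot tell large factorials apart. So an interpreter that stores its state as an ever larger factorial eventually loses track of which program it is running.

\subsection*{Scope}

We work in classical set theory, not in type theory. We do not settle the question of Honsell and Ronchi Della Rocca for arbitrary dcpos. Among pointed dcpos, two cases remain: those that are not continuous, and certain L-domains without a countable basis.

\section{Monads and Domain Models}\label{sec:models}

This section fixes the language and its models, and introduces our finiteness condition. We assume familiarity with directed complete partial orders (dcpos)~\cite{AJ94} and strong monads~\cite{Mog91}.

\begin{defi}[Terms]
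Fix a finite signature $\Sigma$ of effect operations, possibly empty. Values and terms are given by
\[
V ::= x \mid \lambda x.M, \qquad\qquad M,N ::= V \mid M\,N \mid \op(M_1,\dots,M_n),
\]
where $\op\in\Sigma$ has arity $n$. Reduction $\to$ replaces a subterm $(\lambda x.M)\,V$ by $M[V/x]$, in any context. We write $\red$ for its reflexive transitive closure, and put $I=\lambda x.x$, $\true=\lambda x.\lambda y.x$ and $\false=\lambda x.\lambda y.y$.
\end{defi}

We use the call-by-value rule because it is sound in all the models below, including the call-by-name ones.

\begin{defi}[Model]
A \emph{category of domains} is a cartesian closed category whose hom-sets are dcpos, and in which composition, pairing and currying $\Lambda$ are Scott continuous. A \emph{point} of an object $X$ is a morphism $1\to X$.

A \emph{model} consists of a category of domains, a strong monad $T$ on it with unit $\eta$, an object $U$, morphisms
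\[
F:U\to (TU)^U, \qquad G:(TU)^U\to U \qquad\text{with } F\circ G=\id,
\]
and a morphism $\op_U:(TU)^n\to TU$ for each $n$-ary $\op\in\Sigma$.
\end{defi}

Let $\app:TU\times TU\to TU$ run its two arguments in turn, and apply $F$ of the first result to the second. The only property of $\app$ that we use follows from the unit laws:
\begin{equation}\label{eq:app}
\app\circ(\eta\times\eta)=\ev\circ(F\times\id).
\end{equation}
In a context of $m$ variables, a value denotes a morphism $\val V:U^m\to U$, and a term denotes a morphism $\sem M:U^m\to TU$:
\begin{align*}
\val{x_i}&=\pi_i, & \sem V&=\eta\circ\val V,\\
\val{\lambda x.M}&=G\circ\Lambda\sem M, & \sem{M\,N}&=\app\circ\langle\sem M,\sem N\rangle,\\
&& \sem{\op(M_1,\dots,M_n)}&=\op_U\circ\langle\sem{M_1},\dots,\sem{M_n}\rangle.
\end{align*}
The \emph{theory} of a model is the set of pairs of closed terms with equal denotations. The model is \emph{non-trivial} if $\sem\true\neq\sem\false$. Otherwise it equates all closed terms $M$ and $N$, as one sees by applying $\true$ and $\false$ to $\lambda d.M$, $\lambda d.N$ and $I$.

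\begin{exa}
If $T$ is the identity monad and $\Sigma$ is empty, then a model is a reflexive object, and $\sem M$ is the usual interpretation of the untyped $\lambda$-calculus. It validates the unrestricted $\beta$-rule. If $T$ is lifting, we obtain the usual call-by-value models. Other choices of $T$ give exceptions, state, continuations, non-determinism and probability.
\end{exa}

\subsection{Finite Approximation}

The following is Jung's definition of an FS-domain~\cite{Jun90}, read in an arbitrary category of domains.

\begin{defi}[Finitely Approximable]
A morphism $p:U\to U$ is \emph{finitely separated} by a finite set $A$ of points if, for every point $x$ of $U$, there is an $m\in A$ with $p\circ x\le m\le x$. A model is \emph{finitely approximable} if $\id_U$ is the supremum of a directed set of finitely separated morphisms. We fix such a set, and call its elements \emph{approximants}.
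\end{defi}

If $p\le\id$ takes only finitely many values on points, then it is finitely separated by those values.

\begin{exa}[Continuous Semantics]
In the category of dcpos and continuous maps, the condition says that $U$ is an FS-domain. This holds for all Scott domains, all continuous lattices, and all retracts of bifinite domains~\cite[Section~4.2]{AJ94}. So it holds for $D_\infty$, for all graph models, and for all reflexive filter models.
\end{exa}

\begin{exa}[Stable and Relational Semantics]
In the stable and strongly stable semantics~\cite{Ber78,BE91}, the hom-sets are algebraic dcpos under the stable order. Their compact elements have finite traces, and hence finite images. So the compact elements below the identity are approximants.

In the relational semantics~\cite{BEM07}, the points of $U$ are its subsets. The identity is the directed union of the morphisms $\{([a],a)\mid a\in X\}$, for finite $X\subseteq U$, and these act on points by $x\mapsto x\cap X$.

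In these three settings, every model is therefore finitely approximable.
\end{exa}

For countably based domains the condition comes for free, by Jung's classification.

\begin{thm}[{\cite{Jun90}, \cite[Section~4.3]{AJ94}}]\label{thm:jung}
A cartesian closed full subcategory of the category of pointed continuous dcpos consists of FS-domains or consists of L-domains. If all its objects have a countable basis, then it consists of FS-domains.
\end{thm}

\begin{prop}\label{prop:countable}
Let $U$ be a pointed continuous dcpo with a countable basis. If the continuous function space $U^U$ is a retract of $U$, then $U$ is an FS-domain.
\end{prop}

\begin{proof}
The $\lambda$-definable pairing makes $U\times U$ a retract of $U$. So the retracts of $U$ form a cartesian closed full subcategory. They are all pointed, continuous and countably based, and Theorem~\ref{thm:jung} applies.
\end{proof}

\section{Counting Steps in a Domain}\label{sec:steps}

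In the guarded model, abstraction delays a function and application waits for it. So the analogue of $F\circ G$ is not the identity, but adds one step. We now reproduce this in an arbitrary model, letting a map below the identity play the part of the step.

For a morphism $p\le\id_U$, define $\sem M_p$ and $\val V_p$ by the clauses of Section~\ref{sec:models}, with $p\circ G$ in place of $G$. Only the clause for abstraction changes:
\[
\val{\lambda x.M}_p=p\circ G\circ\Lambda\sem M_p.
\]

\begin{lem}\label{lem:steps}
Let $p\le\id_U$.
\begin{enumerate}
\item $\sem{M[V/x]}_p=\sem M_p\circ\langle\id,\val V_p\rangle$, and likewise for substitution into values.
\item If $M\red N$, then $\sem M_p\le\sem N_p$ and $\sem M=\sem N$.
\item $\sem M_p$ and $\val V_p$ depend continuously on $p$. In particular $\sem M_p\le\sem M$, and in a finitely approximable model $\sem M=\sup_p\sem M_p$, where $p$ ranges over the approximants.
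\end{enumerate}
\end{lem}

\begin{proof}
The first statement is the usual induction on terms, which does not use $F\circ G=\id$. The third is also an induction on terms, because every clause is built from composition, pairing and currying.

For the second, consider a redex. By \eqref{eq:app} and the first statement,
\begin{align*}
\sem{(\lambda x.M)\,V}_p
&=\ev\circ\langle F\circ p\circ G\circ\Lambda\sem M_p,\ \val V_p\rangle\\
&\le\ev\circ\langle\Lambda\sem M_p,\ \val V_p\rangle\\
&=\sem{M[V/x]}_p,
\end{align*}
with equality when $p=\id$. Every clause is monotone in the denotations of the subterms, so the same holds for a redex in any context.
\end{proof}

When $p$ is finitely separated, this semantics can only count like a finite automaton. To make that precise we use the Scott numerals, which are the closed values
\[
\num0=\lambda z.\lambda s.z, \qquad\qquad \num{n+1}=\lambda z.\lambda s.\,s\,\num n.
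\]

\begin{lem}[Large Factorials Look Alike]\label{lem:pump}
Let $p\le\id_U$ be finitely separated by a set $A$ of $n_0$ points. Then $\val{\num{i!}}_p\le\val{\num{j!}}$ for all $i,j\ge n_0$.
\end{lem}

\begin{proof}
Let $h=\val{\lambda z.\lambda s.\,s\,x}:U\to U$, in the context consisting of $x$. By Lemma~\ref{lem:steps}(3) we have $\val{\lambda z.\lambda s.\,s\,x}_p\le p\circ h$ and $\val{\num0}_p\le p\circ\val{\num0}$. So Lemma~\ref{lem:steps}(1) gives
\[
\val{\num{n+1}}_p\le p\circ h\circ\val{\num n}_p, \qquad\qquad \val{\num{n+1}}=h\circ\val{\num n}.
\]
Using finite separation, choose $m_0\in A$ and a function $\sigma:A\to A$ such that
\[
p\circ\val{\num0}\le m_0\le\val{\num0}, \qquad\qquad p\circ h\circ m\le\sigma(m)\le h\circ m\quad(m\in A).
\]
Put $m_n=\sigma^n(m_0)$. We show by induction that $\val{\num n}_p\le m_n\le\val{\num n}$. This holds for $n=0$, and the induction step is
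\[
\val{\num{n+1}}_p\le p\circ h\circ m_n\le m_{n+1}\le h\circ m_n\le\val{\num{n+1}}.
\]
Since $A$ has $n_0$ elements, the sequence $(m_n)$ is periodic from index $n_0$ on, with a period of at most $n_0$. If $i,j\ge n_0$, then $i!$ and $j!$ are both at least $n_0$, and both are multiples of the period. Hence
\[
\val{\num{i!}}_p\le m_{i!}=m_{j!}\le\val{\num{j!}}. \qedhere
\]
\end{proof}

\section{Go Theorem: Least Solutions Are Definable}\label{sec:go}

The usual fixed point combinators need not compute least fixed points in a domain model. In this section we construct an iteration operator that does, relative to the least definable element. We first say which recursion equations it solves.

\begin{defi}[System]
A \emph{scheme} $P$ is a closed term that may also contain \emph{unknowns} $X_0,X_1,\dots$ as subterms. We write $P[N_j]_j$ for the result of replacing each $X_j$ by a term $N_j$. A \emph{system} is a partial computable function from $\N$ to schemes.

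Fix a standard enumeration of the systems, and write $P^e_k$ for the value of system $e$ at $k$, if it is defined.
\end{defi}

We read system $e$ as the set of equations $X_k=P^e_k$. Each right-hand side is a delayed computation, which either returns a scheme after finitely many steps or diverges.

Given a sequence $u=(u_j)_j$ of points of $TU$, let $\sem P(u)$ be the denotation of $P$ in which $X_j$ denotes $u_j$. It is continuous in $u$. For closed terms $N_j$ and $p\le\id$, induction on $P$ gives
\begin{equation}\label{eq:scheme}
\sem{P[N_j]_j}=\sem P\big((\sem{N_j})_j\big), \qquad\qquad \sem{P[N_j]_j}_p\le\sem P\big((\sem{N_j}_p)_j\big).
\end{equation}

We need one standard fact about programming in the $\lambda$-calculus. Since we need it for call-by-value reduction, we include a proof in Appendix~\ref{app}.

\begin{lem}\label{lem:program}
Let $(M_a)_{a\in\N}$ be a computable sequence of terms with no free variable other than $r$. Then there is a closed value $R$ such that $R\,\num a\red M_a[R/r]$ for all $a$.
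\end{lem}

Our interpreter has states $(e,k,n)$, where $e$ is a system, $k$ is the unknown being solved for, and $n$ is a clock. Let $c:\N^2\to\N$ be a computable bijection. We store a state as the number
\[
a(e,k,n)=\big(2^n(2\,c(e,k)+1)\big)!\,.
\]
This is the factorial of a number greater than $n$. The map $a$ is injective, its range is decidable, and its inverse is computable.

Define $M_{a(e,k,n)}$ to be $P^e_k[\,r\,\num{a(e,j,n+1)}\,]_j$ if the computation of $P^e_k$ halts within $n$ steps, and $r\,\num{a(e,k,n+1)}$ otherwise. For indices outside the range of $a$, take the term $I$. Let $R$ be given by Lemma~\ref{lem:program}, and write
\[
S^e_{k,n}=R\,\num{a(e,k,n)}.
\]
Then
\begin{align}
S^e_{k,n}&\red P^e_k[S^e_{j,n+1}]_j && \text{if the computation of $P^e_k$ halts within $n$ steps,}\label{eq:now}\\
S^e_{k,n}&\red S^e_{k,n+1} && \text{otherwise.}\label{eq:step}
\end{align}
Finally, put $S^e_k=S^e_{k,0}$ and $\B=S^{e_0}_0$, where $e_0$ is a fixed system that is nowhere defined. None of these terms depends on a model.

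\begin{thm}[Go Theorem]\label{thm:go}
In every finitely approximable model, the point $b=\sem\B$ has the following properties.
\begin{enumerate}
\item $b\le\sem M$ for every closed term $M$.
\item For a system $e$, define an operator $\Phi_e$ on sequences of points of $TU$ by
\[
\Phi_e(u)_k=\begin{cases}\sem{P^e_k}(u)&\text{if $P^e_k$ is defined,}\\ b&\text{otherwise.}\end{cases}
\]
Let $\vec b$ be the constant sequence at $b$. Then
\[
(\sem{S^e_k})_k=\sup_m\,\Phi_e^m(\vec b),
\]
and this is the least fixed point of $\Phi_e$ above $\vec b$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $p$ be an approximant, separated by $n_0$ points. For every $a$ we have
\[
\sem{R\,\num a}_p=\app\circ\langle\sem R_p,\ \eta\circ\val{\num a}_p\rangle,
\]
and $\sem R_p\le\sem R$. So Lemma~\ref{lem:pump} shows that any two states with large clocks are comparable in the following sense:
\begin{equation}\label{eq:key}
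\sem{S^e_{k,n}}_p\le\sem{S^{e'}_{k',n'}}\qquad\text{for all $e,k,e',k'$ and all $n,n'\ge n_0$.}
\end{equation}
Note also that $\B\red S^{e_0}_{0,n}$ for every $n$, by \eqref{eq:step}.

We prove the first statement. Given $M$, choose a system $e$ with $P^e_0=M$. Given $p$, choose $n\ge n_0$ so large that the computation of $P^e_0$ halts within $n$ steps. By Lemma~\ref{lem:steps}(2), \eqref{eq:key} and \eqref{eq:now},
\[
\sem\B_p\le\sem{S^{e_0}_{0,n}}_p\le\sem{S^e_{0,n}}=\sem M.
\]
Taking the supremum over $p$ gives $b\le\sem M$.

We turn to the second statement. Each component of $\Phi_e(\vec b)$ is the denotation of a closed term, by \eqref{eq:scheme}. So $\vec b\le\Phi_e(\vec b)$ by the first statement. As $\Phi_e$ is continuous, $\ell=\sup_m\Phi_e^m(\vec b)$ exists and is its least fixed point above $\vec b$. We show that $\sem{S^e_{k,n}}=\ell_k$ for all $k$ and $n$, by proving two inequalities.

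First, we show by induction on $m$ that
\[
\Phi_e^m(\vec b)_k\le\sem{S^e_{k,n}}\qquad\text{for all $k$ and $n$.}
\]
If $m=0$, or if $P^e_k$ is undefined, the left-hand side is $b$ and the first statement applies. Otherwise, \eqref{eq:step} and \eqref{eq:now} give $S^e_{k,n}\red P^e_k[S^e_{j,n'}]_j$ for some $n'$. By the induction hypothesis and \eqref{eq:scheme},
\[
\Phi_e^m(\vec b)_k=\sem{P^e_k}\big(\Phi_e^{m-1}(\vec b)\big)\le\sem{P^e_k}\big((\sem{S^e_{j,n'}})_j\big)=\sem{S^e_{k,n}}.
\]
Hence $\ell_k\le\sem{S^e_{k,n}}$.

For the converse, it suffices by Lemma~\ref{lem:steps}(3) to fix an approximant $p$ and show that
\[
\sem{S^e_{k,n}}_p\le\ell_k\qquad\text{for all $k$ and $n$.}
\]
If $n\ge n_0$, then \eqref{eq:key} gives
\[
\sem{S^e_{k,n}}_p\le\sem{S^{e_0}_{0,n}}=b\le\ell_k.
\]
For $n<n_0$ we use downward induction on $n$, for all $k$ at once. In case \eqref{eq:step}, we have $\sem{S^e_{k,n}}_p\le\sem{S^e_{k,n+1}}_p\le\ell_k$. In case \eqref{eq:now}, Lemma~\ref{lem:steps}(2) and \eqref{eq:scheme} give
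\[
\sem{S^e_{k,n}}_p\le\sem{P^e_k}\big((\sem{S^e_{j,n+1}}_p)_j\big)\le\sem{P^e_k}(\ell)=\ell_k. \qedhere
\]
\end{proof}

\begin{rem}\label{rem:ext}
The denotation of $S^e_k$ depends only on the partial function that $e$ computes, not on the algorithm or on the number of steps it takes. In particular $\sem{S^e_k}=b$ whenever $P^e_k$ is undefined. The theorem says nothing about the equality of other divergent terms, such as $\Omega$.
\end{rem}

\section{Interaction Trees up to Weak Bisimilarity}\label{sec:trees}

Remark~\ref{rem:ext} says that our operator respects weak bisimilarity on the delay monad. We now extend this to the free combination of delay with effects, allowing equations between the operations.

An \emph{interaction tree}~\cite{XZH19} is a possibly infinite tree with three kinds of node: leaves $\now(M)$ for closed terms $M$, unary nodes $\step$, and $n$-ary nodes $\op$ for $\op\in\Sigma$. If $\Sigma$ is empty, these are the elements of the delay monad on the set of closed terms.

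A \emph{program} for a tree is a computable map that assigns to each state $k\in\N$ a node whose children are states. The tree is the unfolding of state $0$. A program determines a system $e$, in which $P^e_k$ is $M$, $X_j$ or $\op(X_{j_1},\dots,X_{j_n})$ according to the node at $k$. We call $S^e_0$ the \emph{compiled} program.

Let $E$ be a set of equations over $\Sigma$. A \emph{pattern} is a finite interaction tree that may also have variables as leaves. Erasing the steps of a pattern $c$ gives a $\Sigma$-term $\bar c$, in which we treat the leaves $\now(M)$ as additional constants.

\begin{defi}[Weak Bisimilarity Modulo Equations]
A relation $\sim$ on trees is a \emph{weak bisimulation modulo $E$} if, whenever $t\sim t'$, we can write
\[
t=c[t_1,\dots,t_n], \qquad\qquad t'=c'[t'_1,\dots,t'_n],
\]
where $c$ and $c'$ are patterns other than a single variable, $\bar c=\bar c'$ follows from $E$, and $t_i\sim t'_i$ for all $i$. Two trees are \emph{weakly bisimilar modulo $E$} if some such relation relates them.
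\end{defi}

Ordinary weak bisimilarity is such a relation, for every $E$. Indeed, if both trees step forever, take $c=c'=\step(x)$. Otherwise, let $c$ and $c'$ extend to the first node that is not a step.

\begin{thm}\label{thm:trees}
Consider a finitely approximable model in which the operations $\op_U$ satisfy $E$ on the points of $TU$. If two programs have trees that are weakly bisimilar modulo $E$, then the compiled programs have the same denotation.
\end{thm}

\begin{proof}
For a tree $t$, define points $d_m(t)$ of $TU$ by
\begin{align*}
d_0(t)&=b, & d_{m+1}(\step(t))&=d_m(t),\\
d_{m+1}(\now(M))&=\sem M, & d_{m+1}(\op(t_1,\dots,t_n))&=\op_U(d_m(t_1),\dots,d_m(t_n)).
\end{align*}
Each $d_m(t)$ is the denotation of a closed term. So $d_0(t)\le d_1(t)$ by Theorem~\ref{thm:go}(1), and by induction the sequence increases. Let $d(t)$ be its supremum. If $t$ is the tree of a program with system $e$, then $d_m(t)=\Phi_e^m(\vec b)_0$. So $d(t)=\sem{S^e_0}$ by Theorem~\ref{thm:go}(2).

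It remains to show that $d$ respects every weak bisimulation $\sim$ modulo $E$. We also write $\bar c$ for the operation that $\bar c$ induces on points, with $\now(M)$ read as $\sem M$. By continuity and induction on $c$,
\[
d(c[t_1,\dots,t_n])=\bar c\,(d(t_1),\dots,d(t_n)).
\]
If $c$ is not a variable, then another induction on $c$, using that the $d_m$ increase, gives
\[
d_{m+1}(c[t_1,\dots,t_n])\le\bar c\,(d_m(t_1),\dots,d_m(t_n)).
\]
We now show by induction on $m$ that $t\sim t'$ implies $d_m(t)\le d(t')$. For $m=0$ this holds because $b=d_0(t')$. For the induction step, decompose $t$ and $t'$ as in the definition. Then
\begin{align*}
d_{m+1}(t)&\le\bar c\,(d_m(t_1),\dots,d_m(t_n))\\
&\le\bar c\,(d(t'_1),\dots,d(t'_n))\\
&=\bar c'(d(t'_1),\dots,d(t'_n))=d(t').
\end{align*}
So $d(t)\le d(t')$. The converse of $\sim$ is also a weak bisimulation modulo $E$, which gives equality.
\end{proof}

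\section{No-Go Theorems}\label{sec:nogo}

Weak bisimilarity is not recursively enumerable, and we have just seen that every finitely approximable model validates it. So no such model can agree with a proof system. Our first theorem produces an equation on which they disagree, and which does not depend on the model.

\begin{thm}[No-Go Theorem]\label{thm:incomplete}
Let $\mathcal T$ be a recursively enumerable equivalence relation on closed terms that contains $\to$ and does not relate $\true$ to $\false$. From an enumeration of $\mathcal T$ one can compute two closed terms that are not related by $\mathcal T$, but are equal in every finitely approximable model.
\end{thm}

\begin{proof}
The terms $S^e_0$ and $S^e_1$ are computable from $e$. By Kleene's recursion theorem, we can therefore compute a system $e$ that behaves as follows. On input $k$, it enumerates $\mathcal T$ until it finds the pair $(S^e_0,S^e_1)$. It then returns $\true$ if $k=0$, and $\false$ otherwise.

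Suppose that this pair is in $\mathcal T$. Then $P^e_0=\true$ and $P^e_1=\false$. By \eqref{eq:step} and \eqref{eq:now} we get $S^e_0\red\true$ and $S^e_1\red\false$. So $\mathcal T$ relates $\true$ to $\false$, a contradiction.

Hence the pair is not in $\mathcal T$, and $P^e_0$ and $P^e_1$ are undefined. By Theorem~\ref{thm:go}(2), both terms denote $b$ in every finitely approximable model.
\end{proof}

Our second theorem measures how far these models are from being axiomatisable. Let $\psi_0,\psi_1,\dots$ be a standard enumeration of the partial computable functions on $\N$. The set of $i$ for which $\psi_i$ is total is $\Pi^0_2$-complete.

\begin{thm}\label{thm:hard}
There is a computable sequence of pairs of closed terms $(M_i,N_i)$ such that, in every non-trivial finitely approximable model,
\[
\sem{M_i}=\sem{N_i}\quad\text{if and only if}\quad\psi_i\text{ is total}.
\]
Hence the theory of every such model is $\Pi^0_2$-hard.
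\end{thm}

\begin{proof}
We first note that $b\neq\sem\true$ in a non-trivial model. Otherwise $\sem\true\le\sem\false$, by Theorem~\ref{thm:go}(1). Applying both sides to $\false$ and $\true$ gives $\sem\false\le\sem\true$, so the model would be trivial.

Define lazy pairs and their projections by
\[
(M,N)=\lambda z.\,z\,(\lambda d.M)\,(\lambda d.N),\qquad \mathrm{fst}(L)=L\,\true\,I,\qquad \mathrm{snd}(L)=L\,\false\,I,
\]
with $z$ and $d$ fresh. Then $\mathrm{fst}((M,N))\red M$ and $\mathrm{snd}((M,N))\red N$. Given $i$, compute a system $e(i)$ with
\[
P^{e(i)}_{2k}=(X_{2k+1},X_{2k+2}),\qquad\qquad
P^{e(i)}_{2k+1}=\begin{cases}\true&\text{if $\psi_i(k)$ is defined,}\\ \text{undefined}&\text{otherwise.}\end{cases}
\]
Fix $i_0$ with $\psi_{i_0}$ total, and put $M_i=S^{e(i)}_0$ and $N_i=S^{e(i_0)}_0$.

If $\psi_i$ is total, then $\Phi_{e(i)}=\Phi_{e(i_0)}$, so $\sem{M_i}=\sem{N_i}$ by Theorem~\ref{thm:go}(2).

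Suppose that $\psi_i(k)$ is undefined. By Theorem~\ref{thm:go}(2), the denotations of the terms $S^e_j$ form a fixed point of $\Phi_e$, for every $e$. Unfolding with \eqref{eq:scheme}, we obtain
\begin{align*}
\sem{\mathrm{fst}(\mathrm{snd}^k(M_i))}&=\sem{S^{e(i)}_{2k+1}}=b,\\
\sem{\mathrm{fst}(\mathrm{snd}^k(N_i))}&=\sem{S^{e(i_0)}_{2k+1}}=\sem\true.
\end{align*}
These differ, so $\sem{M_i}\neq\sem{N_i}$.
\end{proof}

The bound cannot be improved, since the theory of Scott's $D_\infty$ is $\Pi^0_2$-complete~\cite[Chapters~16 and~19]{Bar84}. We now specialise to the pure $\lambda$-calculus.

\begin{cor}\label{cor:main}
Consider the reflexive objects of the following kinds:
\begin{itemize}
\item FS-domains, and in particular Scott domains and continuous lattices;
\item pointed continuous dcpos with a countable basis;
\item objects of the stable, strongly stable or relational semantics.
\end{itemize}
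There are two closed $\lambda$-terms that are not $\beta\eta$-convertible, but are equal in all of these models. No non-trivial model among them has a recursively enumerable theory. In particular, none has the theory $\lambda\beta$ or $\lambda\beta\eta$.
\end{cor}

\begin{proof}
Take $T$ to be the identity monad and $\Sigma$ to be empty. These models are finitely approximable, by the examples of Section~\ref{sec:models} and Proposition~\ref{prop:countable}. Apply Theorem~\ref{thm:incomplete} to $\beta\eta$-conversion, which separates $\true$ from $\false$ by the Church--Rosser theorem. The remaining claims follow from Theorem~\ref{thm:hard}.
\end{proof}

\begin{rem}
The two theorems place no condition on the monad. So they apply equally to call-by-value: no choice of effects makes a finitely approximable model complete for the computational $\lambda$-calculus~\cite{Mog89}, or for any consistent recursively enumerable extension of it.
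\end{rem}

\section{Related Work}\label{sec:related}

Honsell and Ronchi Della Rocca~\cite{HR92} gave the first $\lambda$-theory that is not the theory of any reflexive cpo, and Salibra~\cite{Sal03} proved a uniform incompleteness theorem for ordered models with a bottom element. These results concern specially constructed theories, and leave $\lambda\beta$ and $\lambda\beta\eta$ open. Honsell and Plotkin~\cite{HP09} study the related question of whether terms that are equal in all Scott models are convertible. Corollary~\ref{cor:main} answers it negatively for the classes listed there.

Three earlier results are closest to ours. Bucciarelli and Salibra~\cite{BS08} show that no graph model has the theory $\lambda\beta$. Berline, Manzonetto and Salibra~\cite{BMS09} show that the order theory of an effective model, or of a graph model, is never recursively enumerable. They deduce that no effective model has the theory $\lambda\beta$ or $\lambda\beta\eta$, and they prove their conjecture on equational theories for effective stable and strongly stable models. Carraro and Salibra~\cite{CS09} report that extensional reflexive Scott domains share equations outside $\lambda\beta\eta$, and that their order theories are not recursively enumerable. Our theorems need neither effectivity nor extensionality, concern the equational theory itself, and hold for every monad. To our knowledge, the definability of least solutions and the $\Pi^0_2$ lower bound are new in this generality.

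In the other direction, Di Gianantonio, Honsell and Plotkin~\cite{DHP95} construct a model with theory $\lambda\beta\eta$, using functions that preserve suprema of $\omega_1$-chains only. So a model can be complete if ordinary continuity is given up.

Several ingredients of our proof are known. Approximating an interpretation by inserting projections goes back to the analysis of $D_\infty$ by Hyland and Wadsworth~\cite[Chapter~19]{Bar84}. The maps $\sem-_p$ are models of reduction, as studied by Selinger~\cite{Sel03} following Plotkin. Selinger also proved that the order on term denotations is discrete in any ordered model with theory $\lambda\beta$ or $\lambda\beta\eta$. Together with Theorem~\ref{thm:go}(1), this gives a second proof that these theories do not occur. Factorial exponents are the standard way to find idempotent powers in finite monoids, and the self-reference in Theorem~\ref{thm:incomplete} is in the style of Visser~\cite{Vis80}. What we add is the storage of a growing state as a factorial, which makes all late states of all programs indistinguishable to each approximant.

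\subsection*{Related Work on Delay and Weak Bisimilarity}

Weak bisimilarity on the delay monad is due to Capretta~\cite{Cap05}. M{\o}gelberg and Paviotti~\cite{MP19} use it to remove the steps from a guarded model of recursive types, and their step-counting interpretation is the pattern for Section~\ref{sec:steps}. M{\o}gelberg and Zwart~\cite{MZ25} use it to obtain distributive laws for theories without drop equations. They also point to interaction trees with equations as unexplored. Theorem~\ref{thm:trees} gives a semantics for such trees with no restriction on the shape of the equations. It assumes a domain model that satisfies them, and does not produce a distributive law.

\section{Conclusion and Future Work}

We asked whether a model of recursion can forget its computation steps without forgetting anything else. For finitely approximable models, and for every monad, we showed the following.
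\begin{itemize}
\item One $\lambda$-definable iteration operator computes least definable solutions in all these models, and so respects weak bisimilarity.
\item One equation outside $\lambda\beta\eta$ holds in all these models.
\item Each non-trivial model has a $\Pi^0_2$-hard theory, and so has no recursively enumerable axiomatisation.
\end{itemize}

The main remaining question is whether finite approximability can be dropped for reflexive dcpos. By Theorem~\ref{thm:jung} and the argument of Proposition~\ref{prop:countable}, a pointed continuous counterexample would have to be an L-domain without a countable basis. Our proof of Lemma~\ref{lem:pump} does not extend to these, because a finite set in an L-domain can have infinitely many minimal upper bounds. For dcpos that are not continuous, we have no substitute for the approximants.

It would also be interesting to describe exactly which equations hold in all finitely approximable models. Theorem~\ref{thm:go} supplies many, but we do not know whether they generate the rest.

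\appendix

\section{Encoding Computable Sequences of Terms}\label{app}

We prove Lemma~\ref{lem:program}. The construction is Kleene's enumerator~\cite[Chapter~8]{Bar84}, adapted to call-by-value reduction; compare~\cite{FS17}.

\subsection{Recursion and Case Distinction}

Let $M$ be a term with free variables among $r$ and $x$. Put
\[
W=\lambda w.\lambda x.\,M[(\lambda y.\,w\,w\,y)/r], \qquad\qquad R=\lambda y.\,W\,W\,y.
\]
Then $R$ is a closed value, and for every value $V$ we have
\begin{equation}\label{eq:rec}
R\,V\red M[R/r,\,V/x].
\end{equation}
For case distinction, let $d$ be fresh. The term $\num n\,(\lambda d.M)\,(\lambda x.\lambda d.N)\,I$ reduces to $M$ if $n=0$, and to $N[\num{n-1}/x]$ otherwise. Nesting this gives a distinction between finitely many cases.

With these constructions and the successor $\lambda x.\lambda z.\lambda s.\,s\,x$, the usual induction on $\mu$-recursive definitions applies. It gives, for each total computable $f:\N\to\N$, a closed value $V_f$ with $V_f\,\num n\red\num{f(n)}$.

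\subsection{The Evaluator}

Write terms with de Bruijn indices, and fix a numbering $\#$ of them from which the outermost constructor and the numbers of its arguments can be computed. Encode lists of values, possibly open, as the values
\[
[\,]=I, \qquad\qquad [V_0,V_1,\dots,V_m]=\lambda z.\,z\,V_0\,[V_1,\dots,V_m].
\]
A non-empty list applied to $\true$ reduces to its head, and applied to $\false$ reduces to its tail.

Since $\Sigma$ is finite, \eqref{eq:rec} and case distinction give a closed value $\mathsf E$ such that, for every value $\rho$,
\begin{align*}
\mathsf E\,\num{\#0}\,\rho&\red\rho\,\true,\\
\mathsf E\,\num{\#(i+1)}\,\rho&\red\mathsf E\,\num{\#i}\,(\rho\,\false),\\
\mathsf E\,\num{\#(M\,N)}\,\rho&\red(\mathsf E\,\num{\#M}\,\rho)\,(\mathsf E\,\num{\#N}\,\rho),\\
\mathsf E\,\num{\#(\lambda M)}\,\rho&\red\lambda x.\,\mathsf E\,\num{\#M}\,(\lambda z.\,z\,x\,\rho),\\
\mathsf E\,\num{\#\op(M_1,\dots,M_n)}\,\rho&\red\op(\mathsf E\,\num{\#M_1}\,\rho,\dots,\mathsf E\,\num{\#M_n}\,\rho).
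\end{align*}
Here $0$ and $i+1$ are de Bruijn indices, and $x$ and $z$ are fresh. The numerals on the right are computed in place by suitable values $V_f$, which is possible because reduction is allowed in any context.

For a term $M$ with free variables among $x_0,\dots,x_m$, we obtain
\begin{equation}\label{eq:eval}
\mathsf E\,\num{\#M}\,[V_0,\dots,V_m]\red M[V_0/x_0,\dots,V_m/x_m].
\end{equation}
For variables this follows by induction on the index, and in general by induction on $M$. The case of abstraction uses that $\lambda z.\,z\,x\,\rho$ is the list $\rho$ extended by the value $x$.

\begin{proof}[Proof of Lemma~\ref{lem:program}]
The function $g(a)=\#M_a$ is total and computable. Let $R$ be given by \eqref{eq:rec} for the term $\mathsf E\,(V_g\,x)\,[r]$. By \eqref{eq:eval},
\[
R\,\num a\red\mathsf E\,(V_g\,\num a)\,[R]\red\mathsf E\,\num{\#M_a}\,[R]\red M_a[R/r]. \qedhere
\]
\end{proof}

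\end{document}
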